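\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\maxinv}{maxinv}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
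\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Resolution of singularities with weighted blow-ups has Ackermannian length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The algorithm of Abramovich--Temkin--W\l{}odarczyk and McQuillan resolves singularities in characteristic zero by repeated weighted blow-ups of the worst singular locus, and it is very fast on examples. Recent work of W\l{}odarczyk and of Brais has lowered the cost of each step. In this paper, we study the number of steps. In dimension $n$, its largest value as a function of the degree lies between two functions of the fast-growing hierarchy, both of level linear in $n$. In particular, the number of steps has no primitive recursive bound, even for cubic hypersurfaces whose only singularity is one double point. The same holds for the number of exceptional divisors of the output. The number of steps is already superpolynomial for surfaces in $\A^3$. We obtain the main lower bound by making the algorithm execute nested loops on the exponents of a polynomial.
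\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{ATW24} and \cite{McQ20}, resolution of singularities in characteristic zero was reduced to the repetition of one operation. A singular subvariety $X$ of a smooth variety $Y$ has an \emph{associated centre}, supported on the locus where a lexicographic invariant $(a_1,\dots,a_l)$ is maximal. The stack-theoretic weighted blow-up of this centre lowers the maximal invariant, and since the invariants are well-ordered, the process stops. It involves no choices and no history. We call it the \textbf{weighted algorithm}; it is also known as the dream algorithm.

Speed has been one of its attractions from the start. It appears in the title of \cite{McQ20}; the efficiency of the algorithm on examples is emphasised in \cite{ATW24}, and was confirmed by the experiments of \cite{Lee20}. The factorial growth in the original construction of the centre was later removed by \cite{Wlo22} and \cite{Bra25}. These improvements concern a single step. The number of steps is a separate matter, on which the well-ordering argument gives no estimate: when one entry of the invariant drops, the later entries may become much larger.

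For classical algorithms, \cite{BGMW11} gives an upper bound in the Grzegorczyk class $\mathcal E^{m+3}$, where $m$ is the dimension; see also \cite{BGMW25}, and see \cite{Bla07,GS20} for monomials and binomials. This bound requires a further nested recursion for each dimension, as the Ackermann function does. It is natural to hope that weighted blow-ups remove such growth. In this paper, we show that the weighted algorithm attains it. To our knowledge, no superpolynomial lower bound for this algorithm was previously known.

\subsection{The length of the weighted algorithm}
Let $L(X)$ be the number of blow-ups that the weighted algorithm performs on $X\subset Y$. Let $L_n(d)$ be the supremum of $L(X)$ over the subvarieties $X\subsetneq\A^n$ whose ideal is generated in degree at most $d$. Writing $F^{(j)}$ for the $j$th iterate of $F$, the \textbf{fast-growing hierarchy} is defined by
\[
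F_0(x)=x+1,\qquad F_{k+1}(x)=F_k^{(x)}(x).
\]
Thus $F_1(x)=2x$, $F_2(x)=2^xx$, and $F_3(x)$ is at least a tower of $x$ twos. A function is \emph{elementarily bounded} if it is bounded by a tower of exponentials of fixed height; any such function is eventually smaller than $F_3$. Every primitive recursive function is eventually smaller than the Ackermann function $k\mapsto F_k(k)$; see \cite{LW70}.

\begin{mainthm}\label{thm:A}
For each $n\geq 54$, there is a constant $c_n$ such that
\[
F_{\lfloor n/54\rfloor}\bigl(\lfloor d/c_n\rfloor\bigr)\;\leq\; L_n(d)\;\leq\; F_{n+4}(d)\qquad\text{for all }d\geq c_n.
\]
The lower bound is achieved by hypersurfaces defined over $\Q$ whose only singularity is a Newton non-degenerate double point. It also bounds from below the number of exceptional prime divisors of their weighted resolution.
\end{mainthm}

High degree is not needed if the dimension is allowed to grow.

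\begin{mainthm}\label{thm:B}
Let $X$ range over the cubic hypersurfaces in $\A^n$ whose only singularity is one double point. No primitive recursive function of $n$ bounds $L(X)$, and none bounds the number of exceptional prime divisors of the weighted resolution of $X$.
\end{mainthm}

The statements about divisors concern the output of the algorithm, so they are independent of how the centres are computed. We also locate the dimension in which polynomial bounds first fail.

\begin{mainthm}\label{thm:C}
We have $L_2(d)\leq d(d-1)/2$ for all $d\geq1$, and $L_3\bigl(2k(k+1)\bigr)\geq 2^{k/2}$ for all $k\geq 1$.
\end{mainthm}

\subsection{Our formalism: positions, markings, and moves}
If all the exponents of a polynomial are even, then its associated centre at the origin is given by weights on the coordinates. Following the origins of the charts, the algorithm becomes a game on the matrix of exponents, in the spirit of Hironaka's polyhedra game \cite{Spi83}. The matrix has a row $u_i$ for each variable and a column for each monomial. A move replaces one row by
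\[
\sum_i w_iu_i-\lambda\one,
\]
where the weights $w_i$ and the weighted order $\lambda$ are imposed by the algorithm. The player chooses only the row, that is, the chart.

We enlarge this game by allowing an arbitrary integral vector $\eps$, the \textbf{marking}, in place of $-\one$. This is what the variables of low weight experience when there is a further block of variables which all have the highest weight: the marking records the degrees of the monomials in that block, minus the order of the polynomial. With a free choice of markings, one can copy, move and erase exponents.

\subsection{Why the algorithm can be slow}
Suppose that a fixed list of markings can transform an exponent $K$ into $F(K)$, for every $K$, while restoring everything else. We call this a \textbf{routine}. Our main construction adds boundedly many variables, with exponents depending linearly on an integer $N$, which supply these markings in turn, $N$ times over. The result is a \textbf{loop}: a matrix on which the actual algorithm transforms $K$ into $F^{(N)}(K)$. Each change of marking costs only a bounded drop in the order of the polynomial.

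A loop is used up once it has run. However, fourteen markings are enough to load it with $N=K$, run it, and restore it. This gives a routine for $K\mapsto F^{(K)}(K)$. Alternating the two constructions climbs the fast-growing hierarchy, at the price of $54$ variables per level.

Nesting loops in this way is the standard route to Ackermannian lower bounds for counter systems \cite{MM81}; compare also the long chains of monomial ideals in \cite{Mor92}. The difficulty here is that the weights cannot be chosen. All of them have to be forced by one matrix, whose size does not depend on $K$.

\subsection{Overview of the paper}
In Section~\ref{sec:game}, we recall the weighted algorithm and translate it into the game. Section~\ref{sec:low} proves Theorem~\ref{thm:C}, which also serves as a first example of a long game. Routines and loops are constructed in Section~\ref{sec:loops}. In Section~\ref{sec:bounds}, we deduce Theorems~\ref{thm:A} and~\ref{thm:B}, deferring one numerical estimate to Appendix~\ref{app}. Finally, Section~\ref{sec:comp} discusses related algorithms.

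\subsection*{Conventions}
We work over an algebraically closed field $\Bbbk$ of characteristic zero. A ``\textbf{subvariety}'' is closed, reduced and of pure dimension, and a ``\textbf{point}'' is a closed point. We write $\N=\Z_{\geq0}$. Inequalities between vectors are understood entry by entry.

\section{Associated centres and the exponent game}\label{sec:game}

\subsection{The weighted algorithm}\label{sub:recall}
We use the terminology of \cite{Bra25}. Let $X=V(\cI)$ be a subvariety of positive codimension in a smooth variety $Y$, and let $p\in X$. A \textbf{marked centre} at $p$ is written $(y_1^{a_1},\dots,y_l^{a_l})$, where $y_1,\dots,y_l$ are part of a regular system of parameters and $a_1\leq\dots\leq a_l$ are positive rational numbers. Its \textbf{weights} are the coprime positive integers $w_i$ proportional to the $1/a_i$. It is determined by its \textbf{invariant} $(a_1,\dots,a_l)$ and by the filtration $\cF_j=(y^\beta:\sum\beta_iw_i\geq j)$. It is \textbf{admissible} if $\sum_{i\leq l}\beta_i/a_i\geq1$ for every monomial $y^\beta$ in the expansion of every element of $\cI$. Invariants are padded with entries $\infty$ and compared lexicographically.

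We shall use the following results of \cite{ATW24}, in the form given in \cite{Bra25}.

\begin{enumerate}[label=(R\arabic*)]
\item\label{R:unique} There is a unique admissible marked centre at $p$ with maximal invariant, the \textbf{associated marked centre} \cite[\S3.1]{Bra25}. It can be written using any parameters $y_1,\dots,y_l$ with $y_i\in\cF_{w_i}\setminus\cF_{w_i+1}$ \cite[\S1.2]{Bra25}.

\item\label{R:funct} The associated marked centre commutes with smooth morphisms $Y'\to Y$. Changing the embedding of $X$ leaves the filtration $\cF_\bullet\cO_X$ unchanged, and changes the invariant only in the number of its leading entries equal to $1$ \cite[\S3.5]{Bra25}.

\item\label{R:global} At the points where the invariant takes its maximal value $\maxinv_X$, these centres glue to a centre on $Y$. The proper transform of $X$ under its weighted blow-up is
\[
X'=[(BX\setminus\mathbf V)/\mathbb G_m],\qquad BX=\Spec_X\cO_X[T^{-1},y_1T^{w_1},\dots,y_lT^{w_l}]\ \text{ locally},
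\]
where $\mathbf V$ is the common zero locus of the $y_iT^{w_i}$. If $X$ is singular, then $\maxinv_{X'}<\maxinv_X$ \cite[\S2 and \S4.1]{Bra25}.
\end{enumerate}

By \ref{R:funct}, all this extends to Deligne--Mumford stacks. The weighted algorithm iterates \ref{R:global}, producing pairs $X_j\subset Y_j$, and $L=L(X)$ is the first index for which $X_L$ is smooth. We call $X_L\to X$ the \textbf{weighted resolution}.

For the blow-up of $\A^n$ with weights $w_1,\dots,w_n\in\N$ on the coordinates, there is an \'etale chart $\A^n$ for each $i$ with $w_i>0$. The blow-down is given there by the substitution
\begin{equation}\label{eq:chart}
x_i\mapsto x_i^{w_i},\qquad x_j\mapsto x_i^{w_j}x_j\quad(j\neq i).
\end{equation}

\subsection{Positions and moves}

\begin{notation}
Let $A$ be a finite set, whose elements we call \textbf{columns}. We write $\delta_a\in\N^A$ for the indicator of $a\in A$, and $\one$ for the vector with all entries $1$. A vector $u\in\N^A$ \textbf{meets} the column $a$ if $u(a)>0$. A \textbf{position} on $A$ is a finite family $U=(u_i)$ of vectors in $\N^A$, called its \textbf{rows}.
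\end{notation}

\begin{definition}[Move]\label{def:move}
Let $\eps\in\Z^A$. An \textbf{$\eps$-weight system} for $U$ consists of an integer $\lambda\geq1$ and a weight $w_i\in\N$ for each row, not all zero, such that:
\begin{enumerate}[label=(\roman*)]
\item $w_i\leq\lambda$ for all $i$, and $\gcd(\lambda,w_1,w_2,\dots)=1$;
\item the vector $v=\lambda\eps+\sum_iw_iu_i$ is non-negative;
\item every row $u_i$ of positive weight has a \textbf{bottleneck}, that is, a column $a$ met by $u_i$ such that $v(a)=0$ and every row meeting $a$ has weight at least $w_i$.
\end{enumerate}
We call $\eps$ the \textbf{marking} and $v$ the \textbf{new row}. An \textbf{$\eps$-move} replaces one row of positive weight by $v$. Weight systems and moves for the marking $-\one$ are called \textbf{plain}, and a \textbf{play} is a sequence of plain moves.
\end{definition}

For a plain weight system, $\lambda=\min_a\sum_iw_iu_i(a)$, so the $w_i$ are themselves coprime. When we specify a weight system, rows which are not mentioned have weight $0$.

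\begin{example}
The exponents of $x^4+xy^4+y^6$ form the rows $(4,1,0)$ and $(0,4,6)$. The weights $(4,3)$ and $\lambda=16$ form a plain weight system with new row $(0,0,2)$. The first column is a bottleneck for $x$, and the second is one for $y$.
\end{example}

\subsection{From plays to blow-ups}
We say that $f\in\Bbbk[x_1,\dots,x_n]$ \textbf{realises} the position $U=(u_1,\dots,u_n)$ if the monomials appearing in $f$ are exactly the $\prod_ix_i^{2u_i(a)}$ for $a\in A$. Different columns may give the same monomial.

\begin{proposition}\label{prop:centre}
Suppose that $f$ is reduced and realises $U$, and let $(\lambda,w)$ be a plain weight system for $U$. The associated marked centre of $V(f)$ at the origin is $(x_i^{2\lambda/w_i}:w_i>0)$. In the $i$th chart of its blow-up, the proper transform is defined by a polynomial realising the position in which $u_i$ is replaced by the new row.
\end{proposition}

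\begin{proof}
We first show that the associated marked centre can be written in the coordinates. The group $\{\pm1\}^n$ of sign changes fixes $f$, so by uniqueness it preserves each $\cF_j$. The coordinates have distinct characters, so for $j\geq1$, the image of $\cF_j$ in $\mathfrak m/\mathfrak m^2$ is spanned by some of the $x_i$. If $x_i$ is one of them, project a lift in $\cF_j$ to the eigenspace of the character of $x_i$. The result is odd in $x_i$ and has linear part $x_i$, so it is a unit multiple of $x_i$. Hence $x_i\in\cF_j$. It follows that the number of coordinates lying in $\cF_j$ is the number of weights that are at least $j$. By \ref{R:unique}, the associated marked centre is therefore $(x_i^{1/\theta^*_i}:\theta_i^*>0)$ for some $\theta^*\in\Q^n_{\geq0}$.

Let $\theta=w/2\lambda$. The corresponding marked centre is admissible by Definition~\ref{def:move}(ii). Suppose that $\theta^*\neq\theta$, and let $t$ be the largest value taken by either vector on the indices where they differ. We claim that no index satisfies $\theta_i=t>\theta_i^*$. Otherwise, let $a$ be a bottleneck of $u_i$. Since
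\[
\sum_j2\theta_ju_j(a)=1\leq\sum_j2\theta_j^*u_j(a),
\]
some row $u_j$ meeting $a$ has $\theta_j^*>\theta_j\geq\theta_i=t$, contrary to the choice of $t$.

Thus $\theta$ and $\theta^*$ have the same entries greater than $t$, and $\{i:\theta_i=t\}\subsetneq\{i:\theta^*_i=t\}$. The invariant given by $\theta^*$ is then smaller than the one given by $\theta$, which contradicts maximality. Hence $\theta^*=\theta$.

Finally, \eqref{eq:chart} keeps distinct monomials distinct, and changes the exponent of $x_i$ in the column $a$ to $2v(a)+2\lambda$. The proper transform is obtained by dividing by $x_i^{2\lambda}$.
\end{proof}

\begin{remark}
The first paragraph is a variant of a known symmetry argument for monomial ideals; see \cite[\S2.6]{ABQTW25}. The comparison of $\theta$ and $\theta^*$ is the bottleneck characterisation of max-min fair allocations \cite[\S6.5]{BG92}, from which we borrow the word.
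\end{remark}

\begin{corollary}\label{cor:play}
Suppose that $f$ is reduced and realises $U$, and let $X=V(f)$.
\begin{enumerate}
\item If a position reached from $U$ by a play has a plain weight system $(\lambda,w)$, then the numbers $2\lambda/w_i$ with $w_i>0$, in increasing order, form $\maxinv_{X_j}$ for some $j<L(X)$.
\item If there is a play of $m$ moves from $U$, then $L(X)\geq m$.
\item If moreover each of these moves has at least three positive weights, then the weighted resolution of $X$ has at least $m$ exceptional prime divisors.
\end{enumerate}
\end{corollary}

\begin{proof}
Say that a position \emph{occurs} at $p\in Y_j$ if there is an \'etale map from a neighbourhood of $0\in\A^n$ to $Y_j$, sending $0$ to $p$, along which $X_j$ pulls back to the zero scheme of a polynomial realising it. Suppose that this position has a plain weight system. Then no column is zero, so the polynomial has order at least $2$, and $X_j$ is singular at $p$. A blow-up whose centre misses $p$ is an isomorphism near $p$. As $X_L$ is smooth, there is a first stage $j'$ with $j\leq j'<L$ whose centre contains $p$. Near $p$, this centre is the one described in Proposition~\ref{prop:centre}. Hence $\maxinv_{X_{j'}}$ is its invariant, and the result of any move with this weight system occurs at a point of $Y_{j'+1}$. By induction, this proves (1) and (2).

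In the situation of (3), each of the $m$ centres has codimension at least $2$ in $X_{j'}$. Its preimage in $X_{j'+1}$ is a non-empty Cartier divisor, so $X_{j'+1}\to X_{j'}$ contracts a prime divisor. The proper transforms of these divisors on $X_L$ are exceptional over $X$. They are distinct because they are contracted at different stages.
\end{proof}

\section{Curves and surfaces}\label{sec:low}
The two propositions of this section prove Theorem~\ref{thm:C}.

\subsection{Plane curves}
\begin{proposition}
For a curve $X\subset\A^2$ of degree $d$, we have $L(X)\leq d(d-1)/2$.
\end{proposition}

\begin{proof}
We show by induction on $a$ that, at any stage, at most $a-1$ of the remaining centres meet the preimage of a point $p$ of multiplicity $a$. This is clear for $a=1$. Let $a\geq2$. As the curve is reduced, the associated marked centre at $p$ has the form $(x^a,y^b)$. Let $f_0$ be the weighted initial form of the equation. It contains $x^a$, after a linear change of parameters if $a=b$. Up to a scalar, we thus have
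\[
f_0=x^{e_0}\prod_{i\geq1}(x^{w_2}-c_iy^{w_1})^{e_i},\qquad\sum_{i\geq0}e_i\leq a,
\]
with distinct non-zero $c_i$. If some $e_i$ were equal to $a$, then a change of parameters would give $f_0=x^a$, and $b$ could be increased. Hence $e_i<a$ for all $i$. The points above $p$ correspond to the indices with $e_i>0$, and have multiplicity at most $e_i$. By induction, the number of centres is at most $1+\sum_{e_i>0}(e_i-1)\leq a-1$.

The proposition now follows from the classical inequality $\sum_pa_p(a_p-1)\leq d(d-1)$ for the multiplicities of a reduced plane curve.
\end{proof}

\subsection{A superpolynomial family of surfaces}
\begin{proposition}\label{prop:surface}
Let $k\geq1$, and let $X\subset\A^3$ be the surface of degree $2k(k+1)$ defined by
\[
f=\sum_{i=0}^k z^{2(k-i)}(xy)^{i(i+1)}.
\]
Then $L(X)\geq2^{k/2}$.
\end{proposition}

\begin{proof}
As a monic polynomial in $z^2$, $f$ has roots of orders $2,4,\dots,2k$ in $xy$, so it is reduced. On the columns $i=0,\dots,k$, consider the vectors
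\[
z(i)=k-i,\qquad t_j(i)=\tfrac12(i-j)(i-j+1).
\]
The vector $t_j$ is non-negative and vanishes only for $i=j-1$ and $i=j$. We have
\[
z+t_j=(k-j)\one+t_{j+1}.
\]
For positive integers $a,b$, let $U(j;a,b)=(z,at_j,bt_j)$, so that $f$ realises $U(0;1,1)$.

Let $j<k$. The weights $(a+b,1,1)$ and $\lambda=(a+b)(k-j)$ form a plain weight system for $U(j;a,b)$, with new row $(a+b)t_{j+1}$. Indeed, column $j$ is a bottleneck for the first row, and column $j+1$ is one for the other two. Replace the second row. The weights $(b,0,1)$ now form a plain weight system with the same bottlenecks and new row $bt_{j+1}$. Replacing the third row, we reach $U(j+1;a+b,b)$. By symmetry, we can also reach $U(j+1;a,a+b)$.

The pairs $(a,b)$ obtained from $(1,1)$ form the tree of \cite{CW00}. A pair determines its parent, so there are $2^j$ distinct pairs at depth $j$. Let $\Sigma_j$ be the set of their sums $a+b$. Both entries of a pair at depth $k$ lie in $\{1\}\cup\Sigma_0\cup\dots\cup\Sigma_{k-1}$, whence
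\[
1+\sum_{j<k}|\Sigma_j|\geq2^{k/2}.
\]
By Corollary~\ref{cor:play}(1), each of the distinct sequences $2(k-j)\cdot(1,s,s)$, for $j<k$ and $s\in\Sigma_j$, is the maximal invariant at some stage before $L(X)$. So is at least one sequence of length two, coming from the weights $(b,0,1)$. The bound follows.
\end{proof}

\section{Routines and loops}\label{sec:loops}
In Proposition~\ref{prop:surface}, the algorithm is slow because there are many short plays. We now construct a single very long play. Throughout this section, positions depend on integer parameters, and a row or vector is called \textbf{constant} if it is independent of them. When columns are adjoined, vectors are extended by zero.

\subsection{Definitions}

\begin{definition}[Instruction]
An \textbf{instruction} on $A$ is a constant triple $(\eps,g,y)\in\Z^A\times A\times\N^A$ such that
\begin{equation}\label{eq:instr}
y(g)+\eps(g)<0.
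\end{equation}
To \textbf{execute} it is to perform a finite sequence of $\eps$-moves, after which the sum of the rows meeting $g$ is equal to $y$.
\end{definition}

Condition \eqref{eq:instr} says that, at the end, the degree of the column $g$ has dropped below the threshold $-\eps(g)$. This drop will be used to pass to the next instruction.

\begin{definition}[Routine]
Let $F\colon\Z_{>0}\to\Z_{>0}$. A \textbf{routine} for $F$ consists of positions $U(K)$, for $K\geq1$, on a set of columns with a distinguished element $\omega$, together with a list of instructions of positive even length, such that:
\begin{enumerate}[label=(\roman*)]
\item one row of $U(K)$ is $o=(2K-1)\delta_\omega$, and every other row is constant and meets a column other than $\omega$;
\item for every $K$, the instructions can be executed in order so as to lead from $U(K)$ to $U(F(K))$ in at least $F(K)-K$ moves.
\end{enumerate}
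\end{definition}

\begin{definition}[Loop]
A \textbf{loop} for $F$ consists of positions $W(N,K)$, for $N\geq0$ and $K\geq1$, on a set of columns $B$, such that:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} one row is $o=(2K-1)\psi$, three \textbf{counter rows} have the form $N\phi_i+\chi_i$ for $i=1,2,3$, and the other rows are constant; here $\psi\neq0$, $\phi_i$ and $\chi_i$ are constant vectors in $\N^B$;
\item\label{L2} every row of $W(0,K)$ other than $o$ meets a column on which $\psi$ vanishes;
\item\label{L3} for $N\geq1$, there is a play of more than $F(K)-K$ moves from $W(N,K)$ to $W(N-1,F(K))$;
\item\label{L4} $W(0,K)$ has a plain weight system whose new row is constant and meets a column on which $\psi$ vanishes.
\end{enumerate}
\end{definition}

Write $F^*(K)=F^{(K)}(K)$. Applying \ref{L3} $K$ times gives
\begin{equation}\label{eq:long}
\text{a play of at least $F^*(K)$ moves from $W(K,K)$ to $W(0,F^*(K))$.}
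\end{equation}
The goal of this section is the following.

\begin{theorem}\label{thm:loops}
For every $k\geq1$, there is a loop for $F_{k-1}$ with $54k-30$ rows. Its number of columns and the entries of the constant vectors in \ref{L1} are bounded by a primitive recursive function of $k$.
\end{theorem}

\subsection{From a loop to a routine}

\begin{lemma}\label{lem:ops}
Each of the following replacements is the execution, in one move, of an instruction.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{op:reset} \textup{(Reset.)} Suppose that the row $u$ meets $g$, and that all other rows meeting $g$ are constant. Then $u$ can be replaced by any $u'\geq0$ such that $u'(g)=0$ and $u'-u$ is constant.
\item\label{op:load} \textup{(Load.)} Suppose that $o=(2K-1)\delta_\omega$ and $q=\delta_\omega+\delta_h$ are the only rows meeting $\omega$, where $h\neq\omega$. Let $\phi\geq0$ be constant, with $\phi(\omega)=0$. Then $o$ can be replaced by $K\phi+\delta_h$. Alternatively, a row $\delta_g$ can be replaced by $K\phi+\delta_h$, provided that no other row meets $g$ and $\phi(g)=0$.
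\item\label{op:unload} \textup{(Unload.)} Suppose that $o=m\psi$, where $m=m(K)$ is a positive integer and $\psi\neq0$ is constant, and let $a$ be a column with $\psi(a)=0$. Suppose that every other row is constant and meets a column, different from $a$, on which $\psi$ vanishes. Then $o$ can be replaced by $m\delta_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{op:reset} Let $y$ be the sum of the other rows meeting $g$, and use the instruction $(u'-u-y,\,g,\,y)$. Take $\lambda=1$ and give weight $1$ to the rows meeting $g$. The new row is $u'$, and $g$ is a bottleneck for all these rows. The left side of \eqref{eq:instr} is $-u(g)$.

\ref{op:load} Take $\lambda=K$ and give weight $1$ to $o$ and $q$, whose sum is $2K\delta_\omega+\delta_h$. To replace $o$, use the instruction $(\phi-2\delta_\omega,\,\omega,\,q)$. To replace $\delta_g$, also give weight $K$ to this row, and use the instruction $(\phi-2\delta_\omega-\delta_g,\,g,\,0)$. In both cases, the new row is $K\phi+\delta_h$ and the left side of \eqref{eq:instr} is $-1$. The column $\omega$ is a bottleneck for $o$ and $q$, and $g$ is one for $\delta_g$.

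\ref{op:unload} Let $u$ be the sum of all the other rows, and put $\eps=\delta_a-\psi-u$. Take $\lambda=m$, and give weight $1$ to $o$ and weight $m$ to the other rows. The new row is $m\delta_a$. The columns in the hypothesis are bottlenecks for the other rows, and any column $g$ met by $\psi$ is one for $o$. Let $y$ be the sum of the constant rows meeting $g$. Then $y(g)+\eps(g)=-\psi(g)<0$, and the move executes $(\eps,g,y)$.
\end{proof}

\begin{example}\label{ex:base}
There is a routine for $F_0$ with two rows and four instructions. Take four columns $\omega,h,a,b$, and the rows $o$ and $q$ of Lemma~\ref{lem:ops}\ref{op:load}. A load, a reset at $h$ and two unloads transform $o$ as follows:
\[
(2K-1)\delta_\omega\ \to\ 2K\delta_a+\delta_h\ \to\ (2K+1)\delta_a\ \to\ (2K+1)\delta_b\ \to\ (2K+1)\delta_\omega.
\]
\end{example}

\begin{proposition}\label{prop:wrap}
If $F$ has a loop with $m$ rows, then $F^*$ has a routine with $m+2$ rows and $14$ instructions.
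\end{proposition}

\begin{proof}
Adjoin six columns $\omega,h,\zeta,\eta_1,\eta_2,\eta_3$ to $B$. The position $U(K)$ consists of the constant rows of the loop, together with
\[
o=(2K-1)\delta_\omega,\qquad q=\delta_\omega+\delta_h,\qquad z=\delta_\zeta,\qquad s_i=\delta_{\eta_i}\quad(i=1,2,3).
\]
By \ref{L2}, each row other than $o$ meets a column other than $\omega$. Put $K'=F^*(K)$.

\emph{Instructions 1--6.} For $i=1,2,3$ in turn, load $s_i$ with $K\phi_i+\delta_h$. The only rows meeting $h$ are then $s_i$ and $q$, so we can reset $s_i$ to $K\phi_i+\chi_i$.

\emph{Instructions 7--8.} Likewise, load $o$ with $2K\psi+\delta_h$, and reset it to $(2K-1)\psi$. The position is now $W(K,K)$, together with $q$ and $z$.

\emph{Instruction 9.} This is $(-\one_B-\delta_\zeta,\,\zeta,\,0)$, where $\one_B$ is the indicator of $B$. Any plain weight system $(\lambda,w)$ on $B$ becomes a weight system for this marking, with the same new row, if we give $z$ the weight $\lambda$ and the bottleneck $\zeta$. We can therefore perform the whole play \eqref{eq:long}, reaching $W(0,K')$. We finish with one more move, which uses the weight system of \ref{L4} and replaces $z$. After it, no row meets $\zeta$, as required.

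\emph{Instructions 10--13.} All rows except $o=(2K'-1)\psi$ are now constant. By \ref{L2} and \ref{L4}, each of $s_1,s_2,s_3,z$ meets a column of $B$ which is not met by $o$. Reset them in turn to $\delta_{\eta_1},\delta_{\eta_2},\delta_{\eta_3},\delta_\zeta$.

\emph{Instruction 14.} Unload $o$ to $(2K'-1)\delta_\omega$; the hypothesis of Lemma~\ref{lem:ops}\ref{op:unload} holds by \ref{L2}.

We have reached $U(K')$, and instruction $9$ alone took more than $K'$ moves.
\end{proof}

\subsection{From a routine to a loop}
We come to the main construction, in which the markings are eliminated.

\begin{proposition}\label{prop:clock}
If $F$ has a routine with $m$ rows and $R-2$ instructions, then $F$ has a loop with $m+3R+4$ rows.
\end{proposition}

The loop has one block of columns for each of $R$ instructions. The markings are stored in \emph{frozen rows}, which are never replaced. Two \emph{clock rows} determine which block contains the columns of least degree. These columns in turn determine which frozen rows belong to the centre, and hence which marking is in force. After each instruction, one extra move replaces the older clock row and activates the next block. The size of the new clock row is copied from a counter.

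\begin{proof}
Note that $R$ is even and at least $4$.

\smallskip
\noindent\emph{Step 1: adding a counter.}
Adjoin four columns $0,\tau,h_1,h_2$ to the routine, and call the resulting set $A$. Adjoin also the row
\[
s=(3RN+1)\delta_\tau+\delta_{h_1}.
\]
Number the given instructions $(\eps_r,g_r,y_r)$ from $3$ to $R$, and put
\[
(\eps_1,g_1,y_1)=(\delta_{h_2}-\delta_{h_1},\,h_1,\,0),\qquad
(\eps_2,g_2,y_2)=(\delta_{h_1}-\delta_{h_2}-3R\delta_\tau,\,h_2,\,0).
\]
These two are resets of $s$. The first can be executed for all $N\geq0$, and the second for $N\geq1$. The given instructions are executed as before, with $s$ of weight $0$. Thus, for $N\geq1$, the $R$ instructions change the parameters $(N,K)$ into $(N-1,F(K))$. Throughout, no row meets the column $0$, and only $s$ meets $\tau$. Moreover, $\eps_r(0)=0$ and $g_r\neq\tau$ for all $r$.

For $-1\leq r\leq R$, set
\[
\mu_r=3R(N+1)-3r.
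\]
For $1\leq r\leq R$, the counter after the $r$th instruction is
\begin{equation}\label{eq:counter}
s=(\mu_r-\kappa_r)\delta_\tau+\sigma_r,
\end{equation}
where $(\kappa_1,\sigma_1)=(3R-4,\delta_{h_2})$, and $(\kappa_r,\sigma_r)=(6R-3r-1,\delta_{h_1})$ for $r\geq2$. The $\kappa_r$ are positive constants, and $\sigma_r(g_r)=\sigma_r(\tau)=0$. For $N\geq1$, we have $\mu_r>\kappa_r$. From now on, the index of any constant is read modulo $R$.

\smallskip
\noindent\emph{Step 2: the columns.}
Choose a positive integer $E$ such that
\begin{equation}\label{eq:E}
E+y_r(a)+\eps_r(a)>\kappa_r\qquad\text{for all $r$ and all $a\in A$.}
\end{equation}
With two new symbols $\flat$ and $\sharp$, let
\[
B=\bigsqcup_{r\in\Z/R}B_r,\qquad B_r=(A\sqcup\{\flat,\sharp\})\times\{r\}.
\]
Define a linear map $\Z^A\to\Z^B$, $u\mapsto\hat u$, by
\[
\hat u(a,r)=u(a)\quad(a\in A),\qquad\hat u(\flat,r)=(E+1)u(g_r),\qquad\hat u(\sharp,r)=(E+1)u(g_r)+u(\tau).
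\]
It preserves non-negativity. Put $T=\hat\delta_\tau$; this is the indicator of the columns $(\tau,r)$ and $(\sharp,r)$. Let $\one_r$ be the indicator of $B_r$, and let $\pi_r$ be the sum of the $\one_{r'}$ with $r'\equiv r\bmod2$. Thus $\pi_{r+2}=\pi_r$ and $\pi_r+\pi_{r+1}=\one$.

\smallskip
\noindent\emph{Step 3: the clock rows.}
Let $H$ be a positive integer, to be fixed in Step~4, and put
\[
\rho_r=\one-\delta_{(\flat,r)}-\delta_{(\sharp,r)}+H(\pi_{r+1}-\one_{r+1}),\qquad
\xi_r=H\mu_r\pi_{r+1}+\hat\sigma_r+\rho_r.
\]
Both vectors are non-negative and vanish exactly on $(\flat,r)$ and $(\sharp,r)$. During the $r$th instruction, the clock rows will be $\xi_{r-2}$ and $\xi_{r-1}$. Since $R\geq4$, both of them meet every column of $B_r$. Since $\mu_{r-2}=\mu_{r-1}+3$, their sum is
\begin{equation}\label{eq:clock}
\xi_{r-2}+\xi_{r-1}=H\mu_{r-1}\one+C_r,\qquad\text{where}\quad
C_r=3H\pi_{r+1}+\hat\sigma_{r-2}+\hat\sigma_{r-1}+\rho_{r-2}+\rho_{r-1}.
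\end{equation}
The vector $C_r$ is constant. As a function of $H$, it is affine, and the coefficient of $H$ is $0$ on $B_r$, is $1$ on the other blocks of the same parity, and is at least $3$ on the blocks of the opposite parity.

\smallskip
\noindent\emph{Step 4: the frozen rows.}
Define constant vectors
\[
p_r''=\kappa_rT+\rho_r,\qquad
P_r=C_r-\hat\eps_r,\qquad
P_r'=C_r+\hat y_r-p_r''-H\pi_{r+1}+T+E\one.
\]
Let $D\in\Z^B$ be equal to $-\min(P_r,P_r')$ on each block $B_r$, and put
\[
p_r=P_r+D,\qquad p_r'=P_r'+D.
\]
We claim that for $H$ sufficiently large, the vectors $p_r,p_r',p_r''$ are non-negative, with the following sets of zeros:
\begin{equation}\label{eq:zeros}
\begin{array}{c|ccc}
\text{row}&p_r&p_r'&p_r''\\\hline
\text{zeros}&A\times\{r\}&\{(\flat,r),(\sharp,r)\}&\{(\flat,r)\}.
\end{array}
\end{equation}
For $p_r''$ this is clear. In both $P_r$ and $P_r'$, the coefficient of $H$ is $0$ on $B_r$ and at least $1$ elsewhere. Indeed, passing from $C_r$ to $P_r'$ lowers it only on the blocks of the opposite parity, and there by at most $2$. Hence $D$ is independent of $H$, and for large $H$, both $p_r$ and $p_r'$ are positive outside $B_r$. On $B_r$, the claim amounts to the signs of $P_r'-P_r$. For $a\in A$, we have
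\[
(P_r'-P_r)(a,r)=E+y_r(a)+\eps_r(a)-1-(\kappa_r-1)\delta_\tau(a)>0
\]
by \eqref{eq:E}. On the other hand, \eqref{eq:instr} gives
\begin{align*}
(P_r'-P_r)(\flat,r)&=E+(E+1)\bigl(y_r(g_r)+\eps_r(g_r)\bigr)<0,\\
(P_r'-P_r)(\sharp,r)&=(P_r'-P_r)(\flat,r)+\eps_r(\tau)-(\kappa_r-1)<0,
\end{align*}
where we used $y_r(\tau)=0$ and $\eps_r(\tau)\leq0$. This proves the claim, and we fix such an $H$.

Finally, choose $M>E$ so large that
\[
p_*=D+M\one-\sum_{r\in\Z/R}(p_r+p_r'+p_r'')
\]
is positive on every column. The frozen rows are $p_*$ and the $3R$ rows $p_r,p_r',p_r''$. Their sum is $D+M\one$.

\smallskip
We now define $W(N,K)$. Its rows are the $\hat u$ for $u$ a row of $U(K)$, the row $\hat s$, the clock rows $\xi_{-1}$ and $\xi_0$, and the frozen rows. There are $m+3R+4$ of them. Condition \ref{L1} holds with $\psi=\hat\delta_\omega$ and with counter rows $\hat s,\xi_{-1},\xi_0$. As for \ref{L2}, each row $\hat u$ other than $o$, including $\hat s$, meets a column $(a,1)$ with $a\in A\setminus\{\omega\}$. Each clock row and each frozen row meets $(0,1)$ or $(0,2)$.

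\smallskip
\noindent\emph{Step 5: simulating the $r$th instruction.}
Let $(u_i)$ be a position on $A$ met during the $r$th instruction, and let $(\lambda,w)$ be the $\eps_r$-weight system used there, with new row $v$. Consider the position on $B$ formed by the $\hat u_i$, the clock rows $\xi_{r-2},\xi_{r-1}$, and the frozen rows. Give weight $w_i$ to $\hat u_i$. Give weight $\lambda$ to both clock rows and to all frozen rows except $p_r$, and call this set of rows $\Theta$. By \eqref{eq:clock}, the sum of the rows in $\Theta$ is
\[
H\mu_{r-1}\one+C_r+D+M\one-p_r=\hat\eps_r+(H\mu_{r-1}+M)\one.
\]
The weighted sum of all the rows is therefore
\[
\hat v+\lambda(H\mu_{r-1}+M)\one.
\]
We have $\hat v(0,r)=0$, and by \eqref{eq:zeros}, the rows meeting $(0,r)$ are exactly those of $\Theta$. So $(0,r)$ is a bottleneck for each of them. If $a$ is a bottleneck for $u_i$, then $(a,r)$ is one for $\hat u_i$: the additional rows meeting it are those of $\Theta$, and $\lambda\geq w_i$. The weights are coprime, since they include $\lambda$ and the $w_i$.

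We have thus found a plain weight system with new row $\hat v$. Consequently, every move of the $r$th instruction lifts to a plain move. Taking $N=0$ and $r=1$, we get a plain weight system for $W(0,K)$ with new row $T+\hat\delta_{h_2}$. This row meets $(\tau,1)$, which proves \ref{L4}.

\smallskip
\noindent\emph{Step 6: advancing the clock.}
Let $N\geq1$, and suppose that the $r$th instruction has just been simulated. Let $\Theta'$ consist of both clock rows, all frozen rows except $p_r'$ and $p_r''$, and the rows $\hat u_i$ such that $u_i$ meets $g_r$. The last group has sum $\hat y_r$ and does not contain $\hat s$. Hence the sum of the rows in $\Theta'$ is
\[
H\mu_{r-1}\one+C_r+D+M\one-p_r'-p_r''+\hat y_r=H\pi_{r+1}-T+(H\mu_{r-1}+M-E)\one.
\]
Give weight $\mu_r$ to the rows of $\Theta'$, and weight $1$ to $\hat s$ and $p_r''$. By \eqref{eq:counter}, we have $\hat s+p_r''=\mu_rT+\hat\sigma_r+\rho_r$. The multiples of $T$ cancel, and the weighted sum of all the rows is
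\[
\xi_r+\mu_r(H\mu_{r-1}+M-E)\one.
\]
Recall that $\xi_r\geq0$ vanishes on $(\flat,r)$ and $(\sharp,r)$. By \eqref{eq:zeros}, the rows meeting $(\flat,r)$ are exactly those of $\Theta'$, so this column is a bottleneck for each of them. The rows meeting $(\sharp,r)$ are those of $\Theta'$ together with $\hat s$ and $p_r''$, so this column is a bottleneck for these two rows. We therefore have a plain weight system with new row $\xi_r$, and we use it to replace $\xi_{r-2}$.

\smallskip
Perform Steps 5 and 6 for $r=1,\dots,R$. At the end, the clock rows are $\xi_{R-1}$ and $\xi_R$. These are the rows $\xi_{-1}$ and $\xi_0$ for the parameter $N-1$, and they are in the right places since $R$ is even. We have reached $W(N-1,F(K))$ in more than $F(K)-K$ plain moves, which proves \ref{L3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
Example~\ref{ex:base} and Proposition~\ref{prop:clock}, with $R=6$, give a loop for $F_0$ with $24$ rows. Given a loop for $F_{k-1}$, Proposition~\ref{prop:wrap} gives a routine for $F_k=F_{k-1}^*$ with two more rows. Proposition~\ref{prop:clock}, with $R=16$, then gives a loop for $F_k$ with $52$ further rows.

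In both propositions, the new constant vectors, including the instructions and the new row in \ref{L4}, are given by explicit formulas. The integers $E,H,M$ need only exceed explicit expressions in the data chosen before them. Thus the dimensions and entries of the new data are bounded by a fixed polynomial in those of the old. Iterating this polynomial gives a primitive recursive bound.
\end{proof}

\section{The length of the weighted algorithm}\label{sec:bounds}

\subsection{The lower bound}

\begin{theorem}\label{thm:lower}
There is a primitive recursive function $c$ with the following property. For all $k,K\geq1$ and $n\geq54k$, there is a polynomial $f$ over $\Q$ in $n$ variables, of degree at most $c(k)K$ and with at most $c(k)+n$ monomials, such that:
\begin{enumerate}
\item the only singularity of $X=V(f)$ is a Newton non-degenerate double point;
\item $L(X)\geq F_k(K)$, and the weighted resolution of $X$ has at least $F_k(K)$ exceptional prime divisors.
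\end{enumerate}
Both conclusions remain true after adding to $f$ a sum of squares of new variables.
\end{theorem}

\begin{proof}
Let $u_1,\dots,u_m$ be the rows of the position $W(K,K)$ of the loop in Theorem~\ref{thm:loops}. They are non-zero, and $m+2\leq n$. For $a\in B$, put $|a|=\sum_iu_i(a)$ and $x^{2a}=\prod_ix_i^{2u_i(a)}$. Let $\ell=1+\max_a|a|$. Using further variables $e,z_1,\dots,z_{n-m-1}$, let $f$ be a general rational linear combination of the monomials
\[
e^{2(\ell-|a|)}x^{2a}\quad(a\in B),\qquad x_i^{2\ell+2},\qquad e^{2\ell+2},\qquad z_j^2.
\]
The bounds on the degree and on the number of monomials follow from \ref{L1} and Theorem~\ref{thm:loops}. The only common zero of these monomials is the origin, so $X$ is smooth elsewhere by Bertini's theorem; in particular, $f$ is reduced. The origin is a double point, and it is Newton non-degenerate because the coefficients are general \cite{Kou76}.

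The polynomial $f$ realises the position whose columns are the listed monomials. Give weight $1$ to $e$ and the $x_i$, and weight $\ell$ to the $z_j$. This is a plain weight system with $\lambda=\ell$; the bottlenecks are the columns of $B$ and the $z_j^2$. After replacing the row of $e$, the monomials are
\[
x^{2a}\quad(a\in B),\qquad e^2x_i^{2\ell+2},\qquad e^2,\qquad z_j^2.
\]
Every play from $W(K,K)$ lifts to this position, by extending each weight system $(\lambda,w)$ with the weight $\lambda$ on $e$ and the $z_j$. Indeed, these rows meet no column of $B$, so the old bottlenecks are unaffected. Every other column is met by one of them, so the new row is non-negative. The columns $e^2$ and $z_j^2$ are their bottlenecks, and are unchanged by the move.

By \eqref{eq:long}, we obtain a play of at least $F_{k-1}^*(K)=F_k(K)$ moves, each with at least three positive weights. Corollary~\ref{cor:play} gives (2). Adding squares of new variables only increases the number of the $z_j$.
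\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $f(x)$ be given by Theorem~\ref{thm:lower} with $K=k$ and $n=54k$, where $x$ now denotes all the variables. Its monomials can be computed by $b$ multiplications, for some primitive recursive $b=b(k)$. Explicitly, there are variables $y_1,\dots,y_b$, products $m_j$ of two factors chosen among $x,y_1,\dots,y_{j-1}$, and a linear form $\Lambda(y)$, such that $\Lambda\equiv f$ modulo the elements $y_j'=y_j-m_j$. Consider the cubic polynomial
\[
\tilde f=\Lambda(y)+\sum_{j=1}^bt_j(y_j-m_j)
\]
in $54k+2b$ variables. The change of variables $y\mapsto y'$ is triangular, and $\Lambda=f(x)+\sum_jy_j'h_j(x,y')$ for some polynomials $h_j$. With $t_j'=t_j+h_j$, we get $\tilde f=f(x)+\sum_jt_j'y_j'$. So an automorphism of affine space takes $\tilde f$ to $f$ plus a sum of $2b$ squares.

Therefore, the only singularity of $V(\tilde f)$ is one double point, and its weighted resolution has at least $F_k(k)$ steps and $F_k(k)$ exceptional prime divisors. A primitive recursive bound in terms of the number of variables would give a primitive recursive bound for $F_k(k)$, which is impossible.
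\end{proof}

\subsection{The upper bound}
Let $S\geq2$ be an integer. We say that a point $p\in X_j$ has \textbf{size at most $S$} if there are a closed subscheme $V\subset\A^m$, with $m\leq S$ and with ideal generated in degree at most $S$, a point $q\in V$, and a smooth morphism from a neighbourhood of $q$ in $V$ to $X_j$ which sends $q$ to $p$. By \ref{R:funct}, the invariant and the associated centre at $p$ can be read off from $V$.

We need two estimates, which we derive in Appendix~\ref{app} from Method~1 of \cite{Bra25}. Put $G(S)=S^{(6S)^S}$.

\begin{lemma}\label{lem:est}
\leavevmode
\begin{enumerate}
\item In any invariant $(a_1,\dots,a_l)$, the denominator of $a_{i+1}$ is at most the product of the numerators of $a_1,\dots,a_i$.
\item For $V\subset\A^m$ as above and $q$ a singular point, the associated marked centre at $q$ can be written $(y_1^{a_1},\dots,y_l^{a_l})$, where the $y_i$ are polynomials. Their degrees, and the numerators and denominators of the $a_i$, are at most $G(S)$.
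\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:step}
There is an absolute constant $c_0\geq4$ such that the following holds for all $S\geq c_0$. We have $G(S)^{2S+1}\leq F_3(S)$, and if all points of $X_j$ have size at most $S$, then all points of $X_{j+1}$ have size at most $F_3(S)$.
\end{lemma}

\begin{proof}
Only the points above the centre need attention. Let $p$ lie on the centre, and take $V=V(I)$, $q$ and $y_1,\dots,y_l$ as above. The weights $w_i$ are at most $G(S)^S$. By \ref{R:funct} and \ref{R:global}, over a neighbourhood of $q$, the scheme $BV\setminus\mathbf V$ is smooth over $X_{j+1}$, and its image contains every point above $p$. There, $BV$ is the subscheme of $\A^{m+l+1}$ whose ideal is obtained by eliminating $T$ from
\[
I+(sT-1,\ y_1'-T^{w_1}y_1,\ \dots,\ y_l'-T^{w_l}y_l)\subset\Bbbk[x,y',s,T].
\]
By \cite{Dub90}, an ideal in $\nu$ variables generated in degree at most $\delta$ has, for any monomial order, a Gr\"obner basis of degree at most $2(\delta^2/2+\delta)^{2^{\nu-1}}$. Applying this to an elimination order, we see that the size of the points above $p$ is elementarily bounded in terms of $S$. So is $G(S)^{2S+1}$, and both are therefore at most $F_3(S)$ for large $S$.
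\end{proof}

It remains to bound the length of a decreasing lexicographic sequence whose growth is controlled. This is a standard kind of argument; compare \cite{FFSS11}.

\begin{theorem}\label{thm:upper}
For all $n$ and $d$, we have $L_n(d)\leq F_{n+4}(\max\{n,d,c_0\})$.
\end{theorem}

\begin{proof}
Let $X\subset\A^n$ have its ideal generated in degree at most $d$, and let $L=L(X)$. Put $S_0=\max\{n,d,c_0\}$ and $S_{j+1}=F_3(S_j)$. By Lemma~\ref{lem:step}, the points of $X_j$ have size at most $S_j$. For $j<L$, let $I_j$ be $\maxinv_{X_j}$, padded with $\infty$ to length $n$. These sequences strictly decrease. We prove by induction on $r=0,\dots,n$ that
\begin{equation}\label{eq:run}
S_{j'}\leq F_{r+3}^{(4)}(S_j)\quad\text{whenever $I_j,\dots,I_{j'-1}$ agree in their first $n-r$ entries.}
\end{equation}
This is clear if $j'=j+1$, which is the only possibility when $r=0$.

Assume \eqref{eq:run} for $r$, and suppose that $I_j,\dots,I_{j'-1}$ agree in their first $i=n-r-1$ entries, with $j'>j+1$. The next entry is non-increasing along this run. Its value $a$ in $I_{j+1}$ is finite, since otherwise $I_j=I_{j+1}$. Let $Q$ be the product of the numerators of the common entries. By Lemmas~\ref{lem:est} and~\ref{lem:step}, the number of values taken by the next entry from $I_{j+1}$ onwards is at most
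\[
Q^2a\leq G(S_{j+1})^{2n+1}\leq S_{j+2}.
\]
Hence the run splits into at most $1+S_{j+2}$ runs to which \eqref{eq:run} applies. Since $4(1+S_{j+2})\leq S_{j+3}$, we obtain
\[
S_{j'}\leq F_{r+3}^{(S_{j+3})}(S_{j+3})=F_{r+4}\bigl(F_3^{(3)}(S_j)\bigr)\leq F_{r+4}^{(4)}(S_j),
\]
which completes the induction. Taking $r=n$ gives $L\leq S_L\leq F_{n+3}^{(4)}(S_0)\leq F_{n+4}(S_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $k=\lfloor n/54\rfloor$ and $c_n=\max\{c(k),n,c_0\}$. Apply Theorem~\ref{thm:lower} with $K=\lfloor d/c_n\rfloor$, and Theorem~\ref{thm:upper}.
\end{proof}

\section{Comparison with other algorithms}\label{sec:comp}

\subsection{Variants to which the lower bounds apply}
The constructions of the associated centre in \cite{ATW24} and \cite{Bra25} define the same blow-ups, so our results apply to both. For a hypersurface, the weak and proper transforms agree. The lower bounds therefore hold for the principalisation algorithm of \cite{ATW24}, which begins with the same blow-ups. A cobordant blow-up \cite{Wlo22} is a smooth cover of the corresponding weighted blow-up, so by \ref{R:funct}, using cobordant blow-ups of the associated centres does not change the number of steps.

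In Theorem~\ref{thm:lower}, the centres pass through a single chain of points, each lying above the previous one. Hence the bound is also unaffected if the components of the locally worst loci are blown up simultaneously.

\subsection{Further questions}
The singularities of Theorem~\ref{thm:lower} are easy to resolve by other means. Being Newton non-degenerate, they are resolved by a toric modification which refines the normal fan of the Newton polyhedron \cite{Var76}, and the number of cones of this normal fan is bounded independently of $K$. Their weighted resolution is large because of the rule that selects the centres.

The logarithmic algorithms of \cite{Que22} and \cite{AQ21} select different centres, and can principalise an ideal generated by boundary monomials in one step. Our lower bounds do not apply to them, and it would be interesting to know their worst-case length. For the weighted algorithm itself, we have made no attempt to optimise the constant $54$, and we do not know the least $n$ for which $L_n$ fails to be elementarily bounded.

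\appendix
\section{Numerical estimates}\label{app}
In this appendix, we prove Lemma~\ref{lem:est}. We first recall Method~1 of \cite[\S3.3]{Bra25}, for an ideal $I$ on a smooth variety of dimension $m$ and a point $q$.

Suppose that the first terms $(y_1^{a_1},\dots,y_i^{a_i})$ have been found. If this marked centre is admissible, it is the associated one; this happens for some $i\leq m$. Otherwise, complete $y_1,\dots,y_i$ to any system of parameters, with partial derivatives $\partial^\beta$, and put
\[
\Delta(\beta)=\sum_{j\leq i}\frac{\beta_j}{a_j},\qquad\Xi(\beta)=\frac{\sum_{j>i}\beta_j}{1-\Delta(\beta)}.
\]
Then $a_{i+1}$ is the minimum of $\Xi(\beta)$ over the pairs $(\beta,f)$ with $f\in I$, $\Delta(\beta)<1$ and $\partial^\beta f(q)\neq0$. For a minimising pair, one may take $y_{i+1}=\partial^{\bar\beta}f$, where $\bar\beta$ is obtained from $\beta$ by lowering a positive entry $\beta_j$, with $j>i$, by one.

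It suffices to let $f$ range over a set of generators of $I$. Indeed, each monomial of an element of $I$ is divisible by a monomial of a generator, and $\Delta$ and $\Xi$ are non-decreasing in $\beta$. We may also multiply $y_{i+1}$ by a unit.

\begin{proof}[Proof of Lemma~\ref{lem:est}]
Let $Q$ be the product of the numerators of $a_1,\dots,a_i$. If $\Delta(\beta)<1$, then $Q(1-\Delta(\beta))$ is an integer between $1$ and $Q$. This proves (1).

For (2), suppose that $M\geq S$ bounds the degrees of $y_1,\dots,y_i$ and the numerators and denominators of $a_1,\dots,a_i$, and that the method has not stopped. Then $i<m$ and $Q\leq M^S$. Complete the $y_j$ to a system of parameters by linear polynomials. Their Jacobian determinant $J$ is a unit at $q$. Both $J$ and the coefficients of the vector fields $J\partial_{y_j}$ have degree at most $mM\leq M^2$. By the quotient rule, if $f$ is a generator of degree at most $S$, then
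\begin{equation}\label{eq:deg}
J^{2|\beta|}\partial^\beta f\quad\text{is a polynomial of degree at most }S+2M^2|\beta|.
\end{equation}

Let $(\beta,f)$ be a minimising pair, with $f$ a generator. Put $\alpha=(\beta_1,\dots,\beta_i,0,\dots,0)$. As $\Delta(\alpha)<1$, we have $|\alpha|\leq M$, so $P=J^{2|\alpha|}\partial^\alpha f$ has degree at most $3M^3$. By minimality, $\nu=\sum_{j>i}\beta_j$ is the order at $q$ of the restriction of $P$ to the smooth germ $V(y_1,\dots,y_i)$. Equivalently, $\nu$ is the length at $q$ of the intersection of $V(y_1,\dots,y_i,P)$ with $m-i-1$ general hyperplanes through $q$. B\'ezout's inequality gives $\nu\leq3M^{S+3}$, whence
\[
a_{i+1}\leq Q\nu\leq3M^{2S+3}.
\]
By (1), the denominator of $a_{i+1}$ is at most $M^S$, so its numerator is at most $3M^{3S+3}$.

Since the $a_j$ are non-decreasing, we have $|\beta|/a_{i+1}\leq\Delta(\beta)+\nu/a_{i+1}=1$. By \eqref{eq:deg}, the next parameter $y_{i+1}=J^{2|\bar\beta|}\partial^{\bar\beta}f$ therefore has degree at most $7M^{2S+5}$.

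As $M\geq S\geq2$, all these bounds are at most $M^{6S}$. We start with $M=S$, and there are at most $S$ steps, so the final bound is $G(S)$.
\end{proof}

\end{document}
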